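\documentclass[twoside,11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate,natbib}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Step}[1]{\textit{Step #1:}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\OPT}{\mathrm{OPT}}

\title{On optimal unbiased weights for coordinated sampling\\ and online speed scaling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Large collections of data sets are often summarised by coordinated samples, in which one hash value decides whether an item is retained in each of the sets. Queries are then answered with non-negative unbiased estimators, and in general none of these is best for all data at once. The \emph{universal ratio} of \citet{cohen2014b} is the smallest factor within which a single estimator can always match the best second moment attainable on each data vector. It was known to lie between $1.44$ and $3.375$.

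We show that it equals $\min_{L>0}(e^L-1)/L^2=1.5441\ldots$. Like \citet{shah2018} in min-wise hashing, we attach explicit weights to the position of the hash value. We form them as an average of exactly unbiased blocks, and bound their norm.

The same weights settle the online speed scaling problem of \citet{yds1995}. For every power exponent $\alpha>1$, we prove that the optimal competitive ratio is exactly
\[
\min_{L>0}\frac{e^{(\alpha-1)L}-1}{(\alpha-1)L^{\alpha}},
\]
for deterministic and randomised algorithms alike. For $\alpha=3$ this is $2.814\ldots$, where the previous bounds were $2.46$ and $6.7$.
\end{abstract}

\section{Introduction}
Random samples are a standard way of summarising data too large to be stored in full. When many data sets on the same items are to be compared, such as traffic logs from successive days, it pays to coordinate the samples. Each item receives a single hash value, and is kept in a given data set when this value falls below a threshold \citep{brewer1972}. Min-wise hashing \citep{broder1997} is the best known scheme of this kind.

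A query such as the distance between two of the data sets is a sum over items, and is estimated one item at a time. The individual estimates should be unbiased, so that their errors cancel, and they should be non-negative. The smaller the hash value of an item, the more one sees of it. \citet{cohen2014a} isolated this structure under the name \emph{monotone estimation}. Since an estimator tuned to one data vector may be poor on another, she measured an estimator by its competitive ratio: the worst case, over data, of its second moment divided by the least second moment attainable on those data.

A related design problem appears in the analysis of $b$-bit min-wise hashing by \citet{shah2018}. They give a weight $w_\ell$ to the event that the first non-zero entry of a row falls in position $\ell$ of a random order. Unbiasedness becomes a linear constraint on the weights, the variance is controlled by $\sum_\ell w_\ell^2$, and they minimise the latter subject to the former. Their final approximation is an average of blocks, each unbiased on its own. When the sparsity of the row is unknown, one sequence of weights has to serve every scale, and their bound acquires a logarithmic factor.

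Choosing weights along the hash order also has a second interpretation. If the order is read as time, then the weights are the speeds of a processor, unbiasedness says that all work is finished, and the norm is the energy used. This leads to three questions:
\begin{enumerate}[(a)]
\item How small a competitive ratio can be guaranteed in every monotone estimation problem?
\item Which problems are the hardest?
\item How well can an online algorithm choose processor speeds so as to meet deadlines with little energy?
\end{enumerate}
Question (a) was posed by \citet{cohen2014a,cohen2014b}, and (c) goes back to \citet{yds1995}. We answer all three with one family of weights.

\subsection{Contributions and organisation of the paper}
For $\alpha>1$ and $L>0$, let
\begin{equation}\label{eq:c}
c_\alpha(L)=\frac{e^{(\alpha-1)L}-1}{(\alpha-1)L^\alpha},\qquad c_\alpha=\min_{L>0}c_\alpha(L).
\end{equation}
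The minimum is attained at the unique positive root $L_\alpha$ of $(\alpha-1)L=\alpha(1-e^{-(\alpha-1)L})$, and $c_\alpha=\alpha^{-1}(e^{L_\alpha}/L_\alpha)^{\alpha-1}$ (Lemma~\ref{lem:const}).

Section~\ref{sec:model} describes monotone estimation and our estimator. In Section~\ref{sec:upper} we show that its $\alpha$th moment is within a factor $c_\alpha$ of the best possible on every data vector. In Section~\ref{sec:lower} we show that no smaller factor can be guaranteed. Section~\ref{sec:speed} extends the construction to jobs with arbitrary release times and deadlines, and identifies $c_\alpha$ as the optimal competitive ratio for online speed scaling. Table~\ref{tab:bounds} compares these values with the best earlier bounds known to us. Two further consequences are given in Section~\ref{sec:ext}, and Section~\ref{sec:disc} is a discussion. The proofs are in the appendix and use no results from elsewhere.

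\begin{table}[ht]
\centering
\begin{tabular}{|l|c|c|c|}
\hline
 & Earlier lower bound & Earlier upper bound & Exact value\\
\hline
Universal ratio & $1.44$ & $3.375$ & $1.5441\ldots$\\
Speed scaling, $\alpha=2$ & $e/2\approx1.36$ & $2.4$ & $1.5441\ldots$\\
Speed scaling, $\alpha=3$ & $e^2/3\approx2.46$ & $6.7$ & $2.814\ldots$\\
Speed scaling, $\alpha\to\infty$ & $e^{\alpha-1}/\alpha$ & $(2+o(1))e^{\alpha+1}$ & $(1+o(1))e^{\alpha-1}/\alpha$\\
\hline
\end{tabular}
\caption{Optimal competitive ratios.}
\label{tab:bounds}
\end{table}

\subsection{Related work}
\citet{cohenkaplan2013} characterised the functions that have non-negative unbiased estimators from coordinated samples. They introduced the lower bound function used below and gave the first estimator with a constant competitive ratio. The L$^*$ estimator of \citet{cohen2014a} has ratio $4$. \citet{cohen2014b} lowered this to $3.375$ and proved the lower bound $1.44$.

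\citet{yds1995} solved the offline speed scaling problem and proposed two online algorithms, Average Rate and Optimal Available. They bounded the ratio of the first by $2^{\alpha-1}\alpha^\alpha$. \citet{bkp2007} showed that the second has ratio $\alpha^\alpha$, and gave an algorithm with ratio $2\{\alpha/(\alpha-1)\}^\alpha e^\alpha$. \citet{bckp2012} obtained $4^\alpha/(2\sqrt{e\alpha})$, with the sharper values $2.4$ and $6.7$ at $\alpha=2$ and $3$, together with the lower bound $e^{\alpha-1}/\alpha$. See \citet{albers2010} for a survey. Under the correspondence of Section~\ref{sec:connection}, L$^*$ is Optimal Available with a common deadline.

With \citet{shah2018} we share the aim of choosing unbiased weights of small norm; their particular geometric and Taylor series weights do not apply here. Several ingredients are borrowed. Geometric grids with a random offset are familiar from online bidding \citep{chrobak2008}. Our way of dividing a job among speeds is the polymatroid greedy algorithm of \citet{edmonds1970}, run at all capacities as in \citet{fujishige1980}. Charging work at its marginal cost underlies the primal--dual analysis of \citet{gupta2012}. The lower bound uses a random instance in the manner of \citet{yao1977}.

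\section{Monotone estimation}\label{sec:model}
\subsection{Notation and model}
We write $x_+=\max(x,0)$ and $[j]=\{1,\ldots,j\}$. Throughout, $L>0$ is a parameter and $\mu=e^L$.

A monotone estimation problem consists of a data domain $V$, a target $f:V\to[0,\infty)$, and a partition of $V$ for each $u\in(0,1]$. The partitions become finer as $u$ decreases. Given data $v$, a seed $u$ is drawn uniformly from $(0,1]$, and we observe $u$ and the cell containing $v$. The seed is the hash value of the item, and the cell is the set of data consistent with the sample.

It is convenient to put $t=1-u$ and to call the cell $\mathcal C_t(v)$. An estimator is a function of the observation. On data $v$ it gives a sequence of weights $t\mapsto s_v(t)$, which we require to be measurable. We call the estimator \emph{valid} if it is non-negative and unbiased, that is, if $s_v\ge0$ and $\int_0^1s_v=f(v)$ for every $v$. We only consider problems that have a valid estimator. Let
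\[
\opt_\alpha(v)=\inf\int_0^1s_v(t)^\alpha\,dt,
\]
where the infimum is over valid estimators. A valid estimator is \emph{$c$-competitive} if $\int s_v^\alpha\le c\,\opt_\alpha(v)$ for all $v$. The universal ratio is the least $c$ for which every problem has a $c$-competitive estimator when $\alpha=2$.

The lower bound function is defined by $W_v(0)=0$ and
\[
W_v(t)=\sup_{t'<t}\,\inf\{f(z):z\in\mathcal C_{t'}(v)\},\qquad 0<t\le1.
\]
It is non-decreasing and left-continuous, and its values on $[0,t]$ are determined by the observation at $t$. If $z\in\mathcal C_{t'}(v)$ then $s_z=s_v$ on $[0,t']$, so a valid estimator has $\int_0^{t'}s_v\le f(z)$. Therefore
\begin{equation}\label{eq:feas}
\int_0^ts_v\le W_v(t)\quad\text{for all }t,\qquad \int_0^1s_v=W_v(1)=f(v).
\end{equation}

\subsection{The connection with speed scaling}\label{sec:connection}
Think of $W_v(t)$ as the amount of work released before time $t$, all of it due at time $1$. Then \eqref{eq:feas} says that a processor with speed $s_v$ never runs ahead of the released work and finishes on time. Its speed may depend only on the past, and its energy is $\int s_v^\alpha$. We use this language from now on.

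\subsection{Construction of the weights}\label{sec:constr}
We drop the subscript $v$. The estimator simulates one machine of each speed $\sigma>0$.
\begin{itemize}
\item[\Step{1}] Let $G(\sigma)=\inf_{0\le r\le1}\{W(r)+\sigma(1-r)\}$. This is the most work that can be finished without exceeding speed $\sigma$.
\item[\Step{2}] Give machine $\sigma$ a copy of the work lying between the levels $G(\sigma/\mu)$ and $G(\sigma)$. Before time $t$ it has received
\[
A_\sigma(t)=\min\{W(t),G(\sigma)\}-\min\{W(t),G(\sigma/\mu)\}.
\]
\item[\Step{3}] Let each machine work as fast as it can, so that by time $t$ it has completed
\[
D_\sigma(t)=\inf_{0\le r\le t}\{A_\sigma(r)+\sigma(t-r)\}.
\]
\item[\Step{4}] Return the weight
\begin{equation}\label{eq:weights}
s(t)=\frac1L\int_0^\infty D_\sigma'(t)\,\frac{d\sigma}{\sigma}.
\end{equation}
\end{itemize}
Here $D_\sigma'(t)$ means $\liminf_{k\to\infty}k\{D_\sigma(t)-D_\sigma(t-1/k)\}$, and $D_\sigma'(0)=0$. Although $G$ depends on the whole of $W$, we will see that $A_\sigma(t)$ depends only on the past. We denote the resulting estimator by $\hat f_L$.

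For a toy example, take $W(t)=1$ for all $t>0$. Then $G(\sigma)=\min(1,\sigma)$, and $s(t)=1/\{L(t+e^{-L})\}$ for $0<t<1-e^{-L}$, after which $s(t)=0$. These weights have integral $1$ and $\alpha$th moment $c_\alpha(L)$.

\section{Moment bounds}\label{sec:upper}
The next result says that no data are worse for $\hat f_L$ than the toy example.

\begin{thm}\label{thm:upper}
In every monotone estimation problem, $\hat f_L$ has the following properties.
\begin{enumerate}[(i)]
\item It is a non-negative unbiased estimator of $f$.
\item For all $\alpha>1$ and all data $v$, we have $\E(\hat f_L^{\,\alpha})\le c_\alpha(L)\,\opt_\alpha(v)$.
\item If some valid estimator is at most $M$ on data $v$, then $\hat f_L\le e^LM/L$ almost surely on $v$.
\end{enumerate}
\end{thm}

The proof is in Section~\ref{app:upper}, and rests on two observations. First, fix $\xi\in[0,1)$ and keep only the machines with speeds $\mu^{\xi+k}$, $k\in\mathbb Z$. Their shares partition the work, and each finishes its share on time. The sum of their speeds is thus an exactly unbiased block, and \eqref{eq:weights} is the average of these blocks over $\xi$.

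Second, $Ls(t)$ is the measure of the set of speeds at which a machine is busy. Its $\alpha$th power is at most the integral of $\alpha\sigma^{\alpha-1}$ over that set. This bound is additive over machines, so only the total load of each machine matters, and not when it is busy. The loads are controlled by the fact that every valid estimator must deliver at least $f(v)-G(\sigma)$ above speed $\sigma$.

\section{Lower bounds}\label{sec:lower}
\begin{thm}\label{thm:lower}
Let $\alpha>1$ and $c<c_\alpha$. There is a monotone estimation problem with a finite data domain in which no valid estimator is $c$-competitive.
\end{thm}

Extra randomisation in the estimator does not help, since averaging over it preserves validity and cannot increase moments. Taking $L=L_2$ in Theorem~\ref{thm:upper} now gives the following.

\begin{cor}
The universal ratio for monotone estimation is $c_2=\min_{L>0}(e^L-1)/L^2=1.5441\ldots$.
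\end{cor}

The hard problem is built from the estimator itself. Work is released in small batches separated by pauses of random length. During a pause the fastest machines run out of work, so $s(t)$ falls, and the next batch raises it again. We choose the lengths of the pauses so that the price $s(t)^{\alpha-1}$ is a martingale. No rule that sees only the past can then gain, on average, by moving work earlier or later.

A unit of work at level $G(y)$ arrives when our speed is $e^Ly/L$, so its price is $(e^Ly/L)^{\alpha-1}$. The same unit adds only $\alpha y^{\alpha-1}$ to the cost of a schedule that knows the future. At $L=L_\alpha$ the ratio of these two quantities is $c_\alpha$. The equation defining $L_\alpha$ also makes all rounds contribute comparable amounts to the expected cost, so that the effects of starting and stopping are negligible. The details are in Section~\ref{app:lower}.

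\section{Online speed scaling}\label{sec:speed}
An instance consists of jobs $j=1,\ldots,n$, listed in order of release. Job $j$ has size $w_j>0$ and a window $I_j=[r_j,d_j]$ with $r_j<d_j$, and becomes known at time $r_j$. A single processor with adjustable speed $s(t)$ must complete each job within its window. Preemption is allowed and the energy used is $\int s^\alpha$. Let $\OPT$ be the least energy of a feasible schedule. An online algorithm is $c$-competitive if its expected energy is at most $c\,\OPT$ on every instance.

Only the first two steps of the construction need to change. For a set $S$ of jobs, let $w(S)$ be its total size and $\rho(S)$ the measure of the union of its windows. Put
\begin{equation}\label{eq:G}
G(S,\sigma)=\min_{P\subseteq S}\{\sigma\rho(P)+w(S\setminus P)\},\qquad
g_j(\sigma)=G([j],\sigma)-G([j-1],\sigma).
\end{equation}
When job $j$ is released, machine $\sigma$ receives a job with window $I_j$ and size
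\[
h_j(\sigma)=g_j(\sigma)-g_j(\sigma/\mu).
\]
Machine $\sigma$ runs at speed $\sigma$ whenever it has work. The real processor runs at $1/L$ times the measure of the set of $\sigma$ whose machines are busy. All machines, real and simulated, serve the pending job with the earliest deadline.

\begin{thm}\label{thm:speed}
Let $\alpha>1$.
\begin{enumerate}[(i)]
\item The algorithm above meets all deadlines and is $c_\alpha(L)$-competitive. Its maximum speed is at most $e^L/L$ times that of any feasible schedule.
\item No online algorithm, deterministic or randomised, is $c$-competitive for any $c<c_\alpha$. This holds even when all jobs have the same deadline.
\end{enumerate}
\end{thm}

Thus the optimal competitive ratio is $c_\alpha$, and it is attained by a deterministic algorithm. Distinct deadlines make the problem no harder than a common one. Lemma~\ref{lem:const} gives $e^{\alpha-1}/\alpha\le c_\alpha<e^{\alpha-1}/(\alpha-1)$, so the lower bound of \citet{bckp2012} has the correct asymptotic form.

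\section{Extensions}\label{sec:ext}
\subsection{Unknown exponent}
The weights depend on $\alpha$ only through $L$. With $L=1$, a single algorithm has ratio $(e^{\alpha-1}-1)/(\alpha-1)$ for all $\alpha>1$ simultaneously, which is within a factor $\alpha/(\alpha-1)$ of optimal. It also has ratio $e$ for the maximum speed, the value shown to be best possible by \citet{bkp2007}.

\subsection{Sums over items}
Suppose that items $i=1,\ldots,m$ have independent seeds and targets $f_i$. Let $V_i$ be the least variance of a valid estimator on the data of item $i$. Adding up the estimators with $L=L_2$ gives an unbiased estimate of $\sum_if_i$ with variance at most $c_2\sum_iV_i+(c_2-1)\sum_if_i^2$.

\section{Discussion}\label{sec:disc}
We have determined the exact cost of choosing unbiased weights without knowing the data, and shown that it is also the exact cost of choosing processor speeds without knowing the future. Both bounds come from one explicit average of unbiased blocks: its norm gives the upper bound, and a random instance on which it is the best response gives the lower bound.

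The guarantee is a worst-case one. In the toy example, constant weights have ratio $1$, whereas ours have ratio $c_\alpha$. It would be useful to have a simple rule with the same guarantee that also does well on easy problems. We have not considered samples drawn with several independent seeds per item, or scheduling on several processors.

\appendix

\section{Upper bound results}\label{app:upper}
\subsection{Preliminary results}
\begin{lem}\label{lem:energy}
Let $s^*\ge0$ be integrable on $\R$, and let $X$ be a measurable function with $0\le X(\sigma)\le\int(s^*-\sigma)_+$ for all $\sigma>0$. Let $\beta:(0,\infty)\times\R\to[0,1]$ be measurable, with
\[
\sigma\int\beta(\sigma,t)\,dt=X(\sigma/\mu)-X(\sigma)\qquad\text{for all }\sigma>0.
\]
Then $s(t)=L^{-1}\int_0^\infty\beta(\sigma,t)\,d\sigma$ has the following properties.
\begin{enumerate}[(i)]
\item $\int s^\alpha\le c_\alpha(L)\int(s^*)^\alpha$ for every $\alpha>1$.
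\item If $s^*\le M$ almost everywhere, then $s\le\mu M/L$ almost everywhere.
\end{enumerate}
\end{lem}
\begin{proof}
For (i) we may assume that $\int(s^*)^\alpha<\infty$. For $x\ge0$,
\begin{equation}\label{eq:power}
x^\alpha=\alpha(\alpha-1)\int_0^\infty\sigma^{\alpha-2}(x-\sigma)_+\,d\sigma.
\end{equation}
Hence $J:=\int_0^\infty\sigma^{\alpha-2}X(\sigma)\,d\sigma\le\int(s^*)^\alpha/\{\alpha(\alpha-1)\}$, which is finite. Fix $t$ and let $m(\sigma)=\int_0^\sigma\beta(\sigma',t)\,d\sigma'$. Since $m(\sigma)\le\sigma$,
\[
\{Ls(t)\}^\alpha=\int_0^\infty\alpha\,m(\sigma)^{\alpha-1}\beta(\sigma,t)\,d\sigma\le\int_0^\infty\alpha\sigma^{\alpha-1}\beta(\sigma,t)\,d\sigma.
\]
Integrating over $t$ gives
\[
L^\alpha\int s^\alpha\le\alpha\int_0^\infty\sigma^{\alpha-2}\{X(\sigma/\mu)-X(\sigma)\}\,d\sigma=\alpha(\mu^{\alpha-1}-1)J,
\]
which proves (i). For (ii), if $\sigma>\mu M$ then $X(\sigma/\mu)=X(\sigma)=0$, so $\beta(\sigma,\cdot)=0$ almost everywhere. Now apply Fubini's theorem and $\beta\le1$.
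\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}
Fix $v$. The function $G$ is non-decreasing and $1$-Lipschitz, and $0\le G(\sigma)\le\min\{\sigma,W(1)\}$. Since $W$ is left-continuous at $1$, we have $G(\sigma)\to W(1)=f(v)$ as $\sigma\to\infty$.

In the infimum defining $G(\sigma)$, every term with $r>t$ is at least $W(t)$. Such terms do not affect $\min\{W(t),G(\sigma)\}$. So $A_\sigma(t)$, $D_\sigma(t)$ and $s(t)$ depend only on $W$ restricted to $[0,t]$, and are functions of the observation. Also $A_\sigma(t)=0$ once $\sigma/\mu\ge W(t)/(1-t)$, so $s(t)$ is finite for $t<1$.

Note that $A_\sigma(t)$ is the length of $[0,W(t)]\cap[G(\sigma/\mu),G(\sigma)]$. It is therefore non-decreasing in $t$, with $A_\sigma(0)=0$ and
\begin{equation}\label{eq:ontime}
A_\sigma(1)-A_\sigma(r)\le\{G(\sigma)-W(r)\}_+\le\sigma(1-r).
\end{equation}
For $t<t'$ we have
\[
D_\sigma(t)\le D_\sigma(t')\le D_\sigma(t)+\sigma(t'-t).
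\]
The second inequality follows by using the same $r$ in both infima. For the first, the terms with $r\le t$ increase, and those with $r>t$ are at least $A_\sigma(t)\ge D_\sigma(t)$. Moreover $D_\sigma(0)=0$, and \eqref{eq:ontime} gives $D_\sigma(1)=A_\sigma(1)=G(\sigma)-G(\sigma/\mu)$.

The function $D_\sigma(t)$ is jointly continuous. Hence $\beta(\sigma,t)=D_\sigma'(t)/\sigma$ is measurable, takes values in $[0,1]$, and satisfies
\[
\sigma\int_0^1\beta(\sigma,t)\,dt=G(\sigma)-G(\sigma/\mu).
\]
By Lemma~\ref{lem:frullani}, $\int_0^1s=f(v)$, which proves (i).

Let $s^*$ be the weights of any valid estimator on $v$, and put $X(\sigma)=f(v)-G(\sigma)\geq0$. By \eqref{eq:feas},
\[
X(\sigma)=\sup_r\{W(1)-W(r)-\sigma(1-r)\}\le\sup_r\int_r^1(s^*-\sigma)\le\int_0^1(s^*-\sigma)_+.
\]
Parts (ii) and (iii) now follow from Lemma~\ref{lem:energy}. \qed

\subsection{Proof of Theorem~\ref{thm:speed} (i)}
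Each $g_j$ is continuous and is known at time $r_j$. We have $g_j(0)=0$, and $g_j(\sigma)=w_j$ for large $\sigma$ because $P=\emptyset$ is then optimal in \eqref{eq:G}. By Lemma~\ref{lem:uncross} with $T=S=[j-1]$, $g_j$ is non-decreasing. Thus $0\le h_j\le g_j$, and Lemma~\ref{lem:frullani} gives
\begin{equation}\label{eq:split}
\frac1L\int_0^\infty h_j(\sigma)\,\frac{d\sigma}{\sigma}=w_j.
\end{equation}

Let $P$ be any set of jobs. Lemma~\ref{lem:uncross} with $\sigma'=\sigma$ shows that
\[
\sum_{j\in P}h_j(\sigma)\le\sum_{j\in P}g_j(\sigma)\le\sum_{j\in P}\{G(P\cap[j],\sigma)-G(P\cap[j-1],\sigma)\}=G(P,\sigma)\le\sigma\rho(P).
\]
By Lemma~\ref{lem:edf}, every simulated machine meets all its deadlines.

Let $\beta(\sigma,t)$ be the indicator that machine $\sigma$ is busy at time $t$. It is measurable, since the backlog of the machine is a maximum of finitely many measurable functions of $(\sigma,t)$. The real speed is $s(t)=L^{-1}\int\beta(\sigma,t)\,d\sigma$. For any interval $I$, machine $\sigma$ is busy within $I$ for a time at least $\sum_{j:I_j\subseteq I}h_j(\sigma)/\sigma$. By \eqref{eq:split}, $\int_Is\ge\sum_{j:I_j\subseteq I}w_j$. Lemma~\ref{lem:edf} now shows that the real processor meets all deadlines.

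Finally, put $X(\sigma)=w([n])-G([n],\sigma)\ge0$. Then
\[
\sigma\int\beta(\sigma,t)\,dt=\sum_jh_j(\sigma)=X(\sigma/\mu)-X(\sigma).
\]
Let $s^*$ be the speed of any feasible schedule. It processes at least $w(P)$ within the union of the windows of $P$, so
\[
X(\sigma)=\max_{P}\{w(P)-\sigma\rho(P)\}\le\int(s^*-\sigma)_+.
\]
Lemma~\ref{lem:energy} completes the proof. \qed

\section{Lower bound results}\label{app:lower}
\subsection{The random instance}\label{app:instance}
Fix $\alpha>1$, integers $K\ge2$ and $N\ge1$, and a number $q>1$. For $j\in\mathbb Z$, put
\[
\sigma_j=q^j,\qquad z_j=\frac1K\sum_{k\le j}\sigma_k=\frac{q^{j+1}}{K(q-1)},\qquad
\lambda_j=z_j^{\alpha-1},\qquad \gamma_j=\frac{z_j^\alpha-z_{j-1}^\alpha}{\sigma_j}.
\]
Both $\lambda_j$ and $\gamma_j$ are positive multiples of $q^{j(\alpha-1)}$. Using Lemma~\ref{lem:q}, we choose $q$ so that
\begin{equation}\label{eq:critical}
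\sum_{j=i}^{i+K-1}\gamma_j=\lambda_{i+K-1}\qquad\text{for all }i.
\end{equation}

All jobs have deadline $1$, and $u$ denotes the time remaining. The instance is generated with the help of machines $j\in\mathbb Z$. Machine $j$ has a backlog $B_j$, which decreases at rate $\sigma_j$ while it is positive. There is also a current \emph{level} $\ell$. Initially $u=1$ and $\ell=K-1$, with $B_j=\sigma_j$ for $j<0$ and $B_j=0$ for $j\ge0$. Round $i\in\{0,\ldots,N-1\}$ starts at level $i+K-1$ and proceeds as follows.
\begin{itemize}
\item[\Step{1}] Release a job of size $w_i=\sigma_iu-B_i$, and add $w_i$ to each of $B_i,\ldots,B_{i+K-1}$.
\item[\Step{2}] Let time run until $B_\ell=0$. If $\ell=i$, the process ends.
\item[\Step{3}] Toss a coin. With probability $(\lambda_\ell-\lambda_{\ell-1})/(\lambda_{i+K}-\lambda_{\ell-1})$, set $\ell=i+K$ and begin round $i+1$. Otherwise decrease $\ell$ by one and return to Step 2.
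\end{itemize}
If round $N$ is reached, no job is released and time runs to $1$ at level $N+K-1$. There are finitely many outcomes. The probabilities are chosen so that a toss leaves the conditional mean of the \emph{price} $\lambda_\ell$ unchanged.

Let $R_i$ be the event that round $i$ is reached, and let $u_i$ be the time remaining at its start. We write $\E(Y;R_i)$ for the expectation of $Y$ times the indicator of $R_i$.

\subsection{Preliminary results}
\begin{lem}\label{lem:inv}
The process has the following properties.
\begin{enumerate}[(i)]
\item At the start of round $i\le N$, we have $u>0$, $B_j=\sigma_ju$ for $j<i$, $B_j=0$ for $j\ge i+K-1$, and $\sigma_{i-1}u\ge B_i\ge B_{i+1}\ge\cdots$.
\item In Step 1, $w_i\ge(1-1/q)\sigma_iu_i$.
\item While time runs in Step 2, the busy machines are exactly those with $j\le\ell$.
\item All tosses occur before time $1$. If the process ends in Step 2, it does so at time $1$ with all backlogs zero.
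\end{enumerate}
\end{lem}
\begin{proof}
We use induction on the round. Property (i) holds initially, and it implies (ii). After Step 1 of round $i$,
\begin{equation}\label{eq:inv}
B_j=\sigma_ju\ \ (j\le i),\qquad B_i\ge B_{i+1}\ge\cdots,\qquad B_j=0\ \ (j>\ell).
\end{equation}
The passage of time preserves \eqref{eq:inv}, because the $\sigma_j$ are increasing. So does lowering the level, which happens only when $B_\ell=0$. By \eqref{eq:inv}, the emptying times $B_j/\sigma_j$ are non-increasing in $j$. They equal $u$ for $j\le i$ and are less than $u$ for $j>i$. This gives (iii) and (iv). If round $i+1$ begins, then \eqref{eq:inv} gives (i) for that round.
\end{proof}

\begin{lem}\label{lem:opt}
For every outcome, $\OPT\le\alpha\sum_i\sigma_i^{\alpha-1}w_i$, where the sum is over the released jobs.
\end{lem}
\begin{proof}
Let the released jobs be $0,\ldots,m$. We first show that
\begin{equation}\label{eq:prefix}
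w_k+\cdots+w_i\le\sigma_iu_k\qquad\text{for }0\le k\le i\le m.
\end{equation}
If $k\ge i-K+1$, then machine $i$ receives all these jobs. Between the releases of jobs $k$ and $i$ it processes at most $\sigma_i(u_k-u_i)$, and its backlog just after the latter is $\sigma_iu_i$. This proves \eqref{eq:prefix} in this case. If $k\le i-K$, then round $k$ lasts at least until machine $k+K-1$ has finished $w_k$. Hence $w_k\le\sigma_i(u_k-u_{k+1})$, and \eqref{eq:prefix} follows by downward induction on $k$.

Put $t_k=1-u_k$ and $t_{m+1}=1$. Let $C$ be the greatest convex function on $[0,1]$ with $C(t_k)\le\sum_{i<k}w_i$ for $0\le k\le m+1$. It is non-decreasing and piecewise linear. Its vertices, including both endpoints, are points $t_k$ at which this inequality is an equality. Therefore $s^*=C'$ is the speed of a feasible schedule.

Fix $\sigma>0$. If $s^*$ ever exceeds $\sigma$, it does so exactly on an interval $(t_k,1)$ that starts at a vertex. By \eqref{eq:prefix},
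\[
\int(s^*-\sigma)_+=w_k+\cdots+w_m-\sigma u_k\le\sum_{i:\sigma_i>\sigma}w_i.
\]
Otherwise the integral is zero and the same bound holds. Multiply by $\alpha(\alpha-1)\sigma^{\alpha-2}$, integrate over $\sigma$, and use \eqref{eq:power}.
\end{proof}

The next lemma is where \eqref{eq:critical} is needed.

\begin{lem}\label{lem:critical}
Let $b_i=\E(\sigma_i^\alpha u_i;R_i)$. There is $\kappa>0$, not depending on $N$, such that $\kappa\le b_i\le1$ for $0\le i\le N$.
\end{lem}
\begin{proof}
Consider
\[
\Phi=\sum_{j\in\mathbb Z}(\lambda_\ell/K-\gamma_j)B_j.
\]
Step 1 leaves $\Phi$ unchanged, by \eqref{eq:critical}. In Step 2, Lemma~\ref{lem:inv} (iii) shows that its derivative is
\[
-\sum_{j\le\ell}(\lambda_\ell/K-\gamma_j)\sigma_j=-\lambda_\ell z_\ell+z_\ell^\alpha=0.
\]
A toss preserves its conditional mean, since it is affine in the price. If the process ends in Step 2, then $\Phi=0$. Writing $\Phi_i$ for the value at the start of round $i$, we obtain
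\[
\E(\Phi_i;R_i)=\Phi_0.
\]

At the start of round $i$ the level is $h=i+K-1$. The coefficients $\lambda_h/K-\gamma_j$ decrease in $j$, and they sum to zero over $i\le j\le h$. In particular they are positive for $j<i$, so $\Phi_0>0$. The backlogs are non-increasing on $i\le j\le h$, so by Chebyshev's sum inequality these terms make a non-negative contribution. By scaling, the terms with $j<i$ contribute exactly $\Phi_0\sigma_i^\alpha u_i$. In the other direction, $B_j\le\sigma_ju_i$ gives $\Phi_i\le\lambda_hz_hu_i$. Thus
\[
\Phi_0\,\sigma_i^\alpha u_i\le\Phi_i\le z_{K-1}^\alpha\,\sigma_i^\alpha u_i.
\]
Taking expectations on $R_i$ proves the lemma with $\kappa=\Phi_0/z_{K-1}^\alpha$.
\end{proof}

\begin{prop}\label{prop:main}
Let $c<c_\alpha$. There are $K$, $q$ and $N$ with the following property. Suppose that $s(t)\ge0$ depends only on the tosses made up to time $t$, and that $\int_0^1s=\sum_iw_i$ for every outcome. Then $\E\int_0^1s^\alpha>c\,\E(\OPT)$.
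\end{prop}
\begin{proof}
By Lemma~\ref{lem:q}, we can fix $K$ and $q$ satisfying \eqref{eq:critical} and $\lambda_{K-1}/\alpha>c$. Let $z(t)$ and $\lambda(t)=z(t)^{\alpha-1}$ be the values of $z_\ell$ and $\lambda_\ell$ at time $t$. The expected total price of the jobs at their release is
\[
\Pi=\E\sum_i\lambda_{i+K-1}w_i=\lambda_{K-1}\,\E\sum_i\sigma_i^{\alpha-1}w_i.
\]
Lemmas~\ref{lem:inv} (ii), \ref{lem:opt} and \ref{lem:critical} give
\begin{equation}\label{eq:Pi}
\Pi\ge\frac{\lambda_{K-1}}{\alpha}\,\E(\OPT),\qquad \Pi\ge\lambda_{K-1}(1-1/q)\kappa N.
\end{equation}

Let $a$ be any speed that depends only on past tosses. Let $Y$ equal a constant $Y_0$, plus the work released so far, minus the integral of $a$ so far. Consider
\begin{equation}\label{eq:mart}
\lambda_\ell Y+\int_0^t\lambda a-\sum_{i\text{ released}}\lambda_{i+K-1}w_i.
\end{equation}
This is unchanged by a release and by the passage of time. A toss preserves its conditional mean, since $Y$ is determined before the toss. Its expectation is therefore always $\lambda_{K-1}Y_0$.

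Take first $a=s$ and $Y_0=0$. Then $Y=0$ at time $1$, so
\[
\E\int_0^1\lambda s=\Pi.
\]
Take next $a=z$ and $Y_0=z_{-1}$, and stop when the process ends or round $N$ begins. By Lemma~\ref{lem:inv} (iii), $Y=K^{-1}\sum_jB_j\ge0$ up to that moment. So the expected integral of $\lambda z=z^\alpha$ up to then is at most $\Pi+\lambda_{K-1}z_{-1}$. Round $N$ adds $\E(z_{N+K-1}^\alpha u_N;R_N)=z_{K-1}^\alpha b_N\le z_{K-1}^\alpha$. Hence
\[
\E\int_0^1z^\alpha\le\Pi+C_0,
\]
where $C_0=\lambda_{K-1}z_{-1}+z_{K-1}^\alpha$ does not depend on $N$.

By convexity, $s^\alpha\ge\alpha\lambda s-(\alpha-1)z^\alpha$. It follows that
\[
\E\int_0^1s^\alpha\ge\alpha\Pi-(\alpha-1)(\Pi+C_0)=\Pi-(\alpha-1)C_0.
\]
By \eqref{eq:Pi}, this exceeds $c\,\E(\OPT)$ when $N$ is large.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:speed} (ii)}
Run the algorithm on the random instance and fix its internal randomness. The speed at which it processes jobs satisfies the hypotheses of Proposition~\ref{prop:main}. Averaging over the internal randomness, its expected energy exceeds $c\,\E(\OPT)$. So on at least one of the finitely many instances its expected energy exceeds $c\,\OPT$. \qed

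\subsection{Proof of Theorem~\ref{thm:lower}}
Let $V$ be the set of outcomes of the random instance in Proposition~\ref{prop:main}, and let $f(v)$ be the total work released. With seed $u=1-t$ we observe the results of the tosses made at times up to $t$. This defines partitions that become finer as $u$ decreases.

We claim that $\opt_\alpha(v)\le\OPT(v)$. Let $s^*$ be the speed at which some feasible schedule for outcome $v$ processes its jobs. Choose $t^\circ<1$ later than every toss of every outcome. For $v'\ne v$, let $t_{v'}$ be the time of the first toss at which $v'$ differs from $v$. Define $s_v=s^*$, and for $v'\neq v$ put
\[
s_{v'}(t)=\begin{cases}
s^*(t)&\text{if }t<t_{v'},\\
0&\text{if }t_{v'}\le t<t^\circ,\\
\{f(v')-\int_0^{t_{v'}}s^*\}/(1-t^\circ)&\text{if }t\ge t^\circ.
\end{cases}
\]
This is a function of the observation, which shows whether $t<t_{v'}$ and identifies $v'$ when $t\ge t^\circ$. It is unbiased. It is non-negative because the jobs released before $t_{v'}$ are common to $v$ and $v'$. This proves the claim, and shows that the problem has a valid estimator.

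Every valid estimator satisfies the hypotheses of Proposition~\ref{prop:main}. Hence for some $v$ we have $\int s_v^\alpha>c\,\OPT(v)\ge c\,\opt_\alpha(v)$. \qed

\section{Technical lemmas}
\begin{lem}\label{lem:const}
Let $\psi(L)=\alpha\int_0^1e^{-(\alpha-1)Lx}\,dx$. The equation $\psi(L)=1$ has a unique positive root $L_\alpha$, at which $c_\alpha(L)$ is minimised. Moreover
\[
c_\alpha=\frac1\alpha\Big(\frac{e^{L_\alpha}}{L_\alpha}\Big)^{\alpha-1},\qquad
\frac{e^{\alpha-1}}{\alpha}\le c_\alpha<\frac{e^{\alpha-1}}{\alpha-1}.
\]
\end{lem}
\begin{proof}
The function $\psi(L)=\alpha(1-e^{-(\alpha-1)L})/\{(\alpha-1)L\}$ decreases strictly from $\alpha$ to $0$. Also
\[
\frac{d}{dL}\log c_\alpha(L)=\frac{(\alpha-1)\{1-\psi(L)\}}{1-e^{-(\alpha-1)L}},\qquad
c_\alpha(L)=\frac{\psi(L)}{\alpha}\Big(\frac{e^L}{L}\Big)^{\alpha-1}.
\]
This gives the first claims. The inequalities follow from $e^L/L\ge e$ and $c_\alpha\le c_\alpha(1)$.
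\end{proof}

\begin{lem}\label{lem:q}
For all large $K$ there is $q=q_K>1$ satisfying \eqref{eq:critical}. These values can be chosen so that $\lambda_{K-1}\to\alpha c_\alpha$ as $K\to\infty$.
\end{lem}
\begin{proof}
Write $q=e^{L/K}$. Since $\gamma_j=\lambda_j(1-q^{-\alpha})/\{K(1-q^{-1})\}$, condition \eqref{eq:critical} says that
\[
\psi_K(L):=\frac{1-q^{-\alpha}}{1-q^{-1}}\cdot\frac1K\sum_{k=0}^{K-1}e^{-(\alpha-1)Lk/K}=1.
\]
Each $\psi_K$ is continuous, and $\psi_K\to\psi$ pointwise. For any $\varepsilon\in(0,L_\alpha)$ and all large $K$, we therefore have $\psi_K(L_\alpha-\varepsilon)>1>\psi_K(L_\alpha+\varepsilon)$. So there are roots converging to $L_\alpha$. Along them $z_{K-1}=q^K/\{K(q-1)\}\to e^{L_\alpha}/L_\alpha$, and Lemma~\ref{lem:const} gives the result.
\end{proof}

\begin{lem}\label{lem:frullani}
Let $g$ be non-decreasing on $(0,\infty)$, with $g(0+)=0$ and a finite limit $g(\infty)$. Then
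\[
\int_0^\infty\{g(\sigma)-g(\sigma/\mu)\}\,\frac{d\sigma}{\sigma}=L\,g(\infty).
\]
\end{lem}
\begin{proof}
The integral over $[a,b]$ equals $\int_{b/\mu}^bg(\sigma)\,d\sigma/\sigma-\int_{a/\mu}^ag(\sigma)\,d\sigma/\sigma$. Let $a\to0$ and $b\to\infty$.
\end{proof}

\begin{lem}\label{lem:uncross}
Let $T\subseteq S$ be sets of jobs, let $j\notin S$, and let $0\le\sigma\le\sigma'$. Then
\[
G(S\cup\{j\},\sigma)-G(S,\sigma)\le G(T\cup\{j\},\sigma')-G(T,\sigma').
\]
\end{lem}
\begin{proof}
Let $P$ attain the minimum in $G(T\cup\{j\},\sigma')$, and let $Q$ attain it in $G(S,\sigma)$. Use $P\cup Q$ in $G(S\cup\{j\},\sigma)$ and $P\cap Q\subseteq T$ in $G(T,\sigma')$. The terms involving $w$ cancel, so it suffices to show that
\[
\sigma\rho(P\cup Q)+\sigma'\rho(P\cap Q)\le\sigma'\rho(P)+\sigma\rho(Q).
\]
This holds because $\rho(P\cup Q)-\rho(Q)\le\rho(P)-\rho(P\cap Q)$, and the right-hand side is non-negative.
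\end{proof}

The last lemma is classical \citep{horn1974}.

\begin{lem}\label{lem:edf}
Suppose that a speed function $s\ge0$ satisfies $\int_Is\ge\sum_{j:I_j\subseteq I}w_j$ for every interval $I$. Then serving the pending job with the earliest deadline, at speed $s$, meets all deadlines.
\end{lem}
\begin{proof}
Suppose a job is unfinished at its deadline $d$. Let $r$ be the earliest time such that some job with deadline at most $d$ is pending throughout $[r,d]$. During $[r,d]$ the processor works only on such jobs. By the choice of $r$, all those it works on were released at or after $r$, as was the unfinished job. The jobs with windows in $[r,d]$ therefore have total size greater than $\int_r^ds$, a contradiction.
\end{proof}

\end{document}
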